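\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.4in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{notn}{Notation}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\MT}{\mathbf{MT}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Frob}{Frob}

\title{Phantom Abelian Varieties and Monodromy}
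\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a smooth projective variety over $K \subset \C$ whose cohomology in degree $2n+1$ has Hodge level one. Mazur asked whether the Galois representations $H^{2n+1}(X_{\overline K}, \Q_\ell(n))$ are those of an abelian variety over $K$. We show that they are, even integrally, whenever $X_\C$ lies in a family whose monodromy commutes only with endomorphisms of Hodge structures. This holds, for instance, if the intermediate Jacobian of $X$ has endomorphism ring $\Z$ and varies when $X$ is deformed. Nothing is assumed about algebraic cycles. The proof compares two Galois actions on the same local system by means of their Newton polygons. The same comparison extends Moonen's theorem on the Mumford--Tate conjecture for families of K3 type from degree two to all even degrees, apart from one case of rank four.
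\end{abstract}

\tableofcontents

\section{Introduction}

Let $f : \mathcal{X} \to S$ be a smooth projective morphism, with $S$ a smooth connected quasi-projective complex variety. It can happen that the variation of Hodge structure $R^i f_* \Q(m)$ also occurs in the cohomology of an abelian scheme over $S$. The basic examples are given by intermediate Jacobians and by the Kuga--Satake construction. The $\ell$-adic completion of each fibre then carries two Galois actions, one from $\mathcal{X}$ and one from the abelian scheme. The Hodge conjecture predicts that they agree on an open subgroup. Our aim is to prove this prediction under a condition on monodromy alone.

\begin{defn}
\label{maindef}
A polarizable variation of rational Hodge structure on $S$ is called:
\begin{itemize}
\item[(i)] \emph{geometric} if it is given as the image of an idempotent of some $R^i f_* \Q(m)$ induced by a cycle $e \in \mathrm{CH}^*(\mathcal{X} \times_S \mathcal{X})_\Q$;
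\item[(ii)] \emph{abelian} if it is given as a direct summand of the variation $R^j \pi_* \Q(r)$, for an abelian scheme $\pi : \mathcal{A} \to S$ of positive relative dimension;
\item[(iii)] \emph{rigid} if every endomorphism of its local system is an endomorphism of variations of Hodge structure.
\end{itemize}
\end{defn}

\begin{notn}
For a subfield $K \subset \C$ we write $\overline K$ for its algebraic closure in $\C$, and $\Gamma_K = \Gal(\overline K/K)$. For a $\Q$-vector space $V$ we write $V_\ell = V \otimes \Q_\ell$.
\end{notn}

\begin{notn}
Let $V$ be a fibre of a geometric or abelian variation. Then $\Gamma_K$ acts on $V_\ell$ for every sufficiently large finitely generated $K \subset \C$. (In the abelian case this uses a theorem of Deligne, recalled in Section \ref{factssec}.) We write $\G_\ell(V)$ for the identity component of the Zariski closure of the image, which does not depend on $K$, and $\MT(V)$ for the Mumford--Tate group. A linear map between two such $\ell$-adic spaces is called \emph{Tate} if it is $\Gamma_K$-equivariant for some finitely generated $K$.
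\end{notn}

Both of our applications rest on the following comparison.

\begin{thm}
\label{mainthm}
Let $\V$ be a rigid geometric variation on $S$, let $\W$ be an abelian variation on $S$, and let $\varphi : \W \to \V$ be an isomorphism of variations of Hodge structure. Then $\varphi_s \otimes \Q_\ell$ is Tate for every $s \in S(\C)$ and every prime $\ell$.
\end{thm}

\begin{cor}
\label{maincor}
In this situation, $\G_\ell(\V_s)$ is reductive and contained in $\MT(\V_s)_{\Q_\ell}$ for all $s$ and $\ell$. Thus the Galois representations on the fibres of $\V$ are semisimple, and every Hodge tensor on a fibre is fixed by an open subgroup.
\end{cor}

\begin{proof}
For $\W_s$ these are theorems of Faltings and Deligne. The map $\varphi_s$ identifies the Mumford--Tate groups, and by Theorem \ref{mainthm} it identifies the groups $\G_\ell$.
\end{proof}

In Section \ref{reductionsec} we reduce Theorem \ref{mainthm} to the case where the families and the point $s$ are defined over a number field $k$, and $\Gamma_k$ acts on the $\ell$-adic cohomology of $\mathcal{A}_s$ through its Mumford--Tate group for every $\ell$. Use $\varphi_s$ to identify $\W_s$ with $V = \V_s$, and let $\rho^{\V}_\ell$ and $\rho^{\W}_\ell$ be the two actions of $\Gamma_k$ on $V_\ell$. Let $D \subset \End(V)$ be the commutant of the monodromy group, which is a semisimple $\Q$-algebra. We study the \emph{discrepancy}
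\[ c_\ell(\sigma) = \rho^{\V}_\ell(\sigma)\, \rho^{\W}_\ell(\sigma)^{-1}, \qquad \sigma \in \Gamma_k . \]
In Section \ref{discsec} we prove:

\begin{prop}
\label{discprop}
~
\begin{itemize}
\item[(i)] For each $\ell$, the action $\rho^{\W}_\ell$ commutes with $D$, and $c_\ell$ is a continuous homomorphism $\Gamma_k \to D_\ell^\times$. It is unramified at almost all places, and it has finite image on the inertia groups above $\ell$.
\item[(ii)] Fix $\ell$. For almost all places $v$ of $k$, the characteristic polynomials of $\rho^{\V}_\ell(\Frob_v)$ and $\rho^{\W}_\ell(\Frob_v)$ have rational coefficients and the same $p$-adic Newton polygon, where $p$ is the residue characteristic of $v$.
\end{itemize}
\end{prop}

\noindent Part (ii), for a single $\ell$, is obtained by applying part (i) to all the other primes.

\begin{proof}[Proof of Theorem \ref{mainthm} (assuming \ref{discprop})]
We must show that $c_\ell$ has finite image. We will use the following standard fact twice.

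\begin{claim}
\label{cftclaim}
Let $k'$ be a number field, and let $\chi$ be a continuous homomorphism from $\Gamma_{k'}$ to the additive or multiplicative group of a finite extension of $\Q_\ell$. If $\chi$ is unramified at almost all places and has finite image on the inertia groups above $\ell$, then $\chi$ has finite image.
\end{claim}

\begin{proof}
At a place of residue characteristic $p \neq \ell$, the image of inertia is virtually pro-$\ell$. By local class field theory it is also virtually pro-$p$, so it is finite. The images of all the inertia groups therefore generate a finite group. Modulo this group, $\chi$ factors through the narrow class group of $k'$.
\end{proof}

Write $D \otimes \Qb_\ell = \prod_i \End(P_i)$, and correspondingly
\[ V \otimes \Qb_\ell = \bigoplus_i U_i \otimes P_i . \]
By Proposition \ref{discprop}(i), $\rho^{\W}_\ell$ acts through the factors $U_i$ and $c_\ell$ acts through the factors $P_i$. By Claim \ref{cftclaim}, each character $\det(c_\ell \mid P_i)$ has finite order.

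Let $v \nmid \ell$ be a place of good reduction to which Proposition \ref{discprop}(ii) applies. Let $\alpha_{ij}$ and $\beta_{ih}$ be the eigenvalues of $\Frob_v$ on $U_i$ and on $P_i$. The eigenvalues of $\rho^{\V}_\ell(\Frob_v)$ are the $\alpha_{ij}\beta_{ih}$, and those of $\rho^{\W}_\ell(\Frob_v)$ are the $\alpha_{ij}$, each repeated $\dim P_i$ times. Both lists consist of Weil numbers of the same weight. Hence each $\beta_{ih}$ is algebraic, is a unit away from $p$, and has absolute value $1$ at every archimedean place.

Choose any extension of the $p$-adic valuation to $\Qb$, and let $a_{ij}$ and $b_{ih}$ be the valuations of $\alpha_{ij}$ and $\beta_{ih}$. Since the two Newton polygons agree,
\[ 0 = \sum_{i,j,h} \big( (a_{ij} + b_{ih})^2 - a_{ij}^2 \big) = 2 \sum_i \Big( \sum_j a_{ij} \Big) \Big( \sum_h b_{ih} \Big) + \sum_{i,j,h} b_{ih}^2 . \]
But $\sum_h b_{ih} = 0$, because $\prod_h \beta_{ih}$ is a root of unity. So every $b_{ih}$ vanishes. By Kronecker's theorem the $\beta_{ih}$ are roots of unity. They have degree at most $\dim V$ over $\Q_\ell$, so their orders divide an integer $N$ independent of $v$.

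By the Chebotarev density theorem, the identity $(g^N - 1)^{\dim V} = 0$ holds on the image of $c_\ell$, hence on its Zariski closure. The identity component of this closure is therefore unipotent. If it were nontrivial it would surject onto $\mathbb{G}_a$. We would then have a finite extension $k'/k$ and a homomorphism $\Gamma_{k'} \to \Q_\ell$ with infinite image factoring through $c_\ell$, contradicting Claim \ref{cftclaim}.
\end{proof}

Our first application concerns a question of Mazur \cite{Mazur}. Let $X$ be a smooth projective variety over a number field $K$, and suppose that $H^{2n+1}(X_\C, \Q)$ has \emph{level one}, meaning that only the Hodge types $(n+1,n)$ and $(n,n+1)$ occur. Is there an abelian variety $A$ over $K$ with $H^1(A_{\overline K}, \Q_\ell) \cong H^{2n+1}(X_{\overline K}, \Q_\ell(n))$ for all $\ell$? Such an $A$ is called a \emph{phantom} for $X$.

\begin{thm}
\label{phantomthm}
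Let $X$ be a smooth projective geometrically connected variety over a field $K \subset \C$, such that $H^{2n+1}(X_\C, \Q)$ has level one. Let $J$ be its intermediate Jacobian. Suppose that $X_\C$ is a fibre of a family $f : \mathcal{X} \to S$ for which $R^{2n+1} f_* \Q$ is rigid. Then there is an abelian variety $A$ over $K$, with $A_\C$ isogenous to $J$, such that
\[ H^1(A_{\overline K}, \Z_\ell) \cong H^{2n+1}(X_{\overline K}, \Z_\ell(n))/\mathrm{torsion} \]
as $\Gamma_K$-modules for every prime $\ell$. The rigidity hypothesis holds in each of the following cases:
\begin{itemize}
\item[(a)] at some $s \in S(\C)$, the map $H^{n+1,n}(\mathcal{X}_s) \to \Hom(T_s S, H^{n,n+1}(\mathcal{X}_s))$ induced by the Gauss--Manin connection is injective;
\item[(b)] the period map is not constant, and $\End(J) \otimes \Q$ is $\Q$ or an imaginary quadratic field;
\item[(c)] $J$ is simple, and the monodromy group contains a nontrivial unipotent element.
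\end{itemize}
\end{thm}

\noindent The family need not be defined over $K$. Deligne \cite{DelNiveau} constructed phantoms for complete intersections of level one, using their large monodromy, and the idea of comparing the two Galois actions through monodromy is his. Achter, Casalaina-Martin and Vial \cite{ACV1, ACV2} constructed phantoms when the cohomology has geometric coniveau $n$, that is, when the generalized Hodge conjecture holds for it. Theorem \ref{phantomthm} needs no algebraic cycles on any fibre. It also allows the commutant $D$ to be noncommutative, in which case neither Schur's lemma nor class field theory suffices to control the discrepancy.

\begin{rem}
We do not answer Mazur's question in full. Our method says nothing about a variety that lies in no family with rigid variation.
\end{rem}

For the second application, say that a weight zero variation is \emph{of K3 type} if $h^{1,-1} = 1$ and $h^{p,-p} = 0$ for $p > 1$. Let $T$ be the orthogonal complement of the Hodge classes in a very general fibre. By Zarhin \cite{Zarhin}, its algebra of Hodge endomorphisms is a totally real or CM field $E$. Let $E_0$ be the maximal totally real subfield of $E$.

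\begin{thm}
\label{k3thm}
Let $\V$ be a geometric variation of K3 type with nonconstant period map. Suppose that $\dim_{E_0} T \neq 4$, which is automatic if $\dim_\Q T$ is not divisible by $4$. Then the Mumford--Tate conjecture holds for every fibre: $\G_\ell(\V_s) = \MT(\V_s)_{\Q_\ell}$ for all $s \in S(\C)$ and all $\ell$.
\end{thm}

\noindent For $\V \subset R^2 f_* \Q(1)$ this is a theorem of Moonen \cite{Moonen}, building on work of Andr\'e \cite{AndreHK}, and there the case of rank four is covered as well. Our result holds in every even degree. It applies, for example, to families of fourfolds with $h^{4,0} = 0$ and $h^{3,1} = 1$, where there is no Lefschetz theorem on $(1,1)$-classes to appeal to.

Our rigidity condition is analogous to the condition on constant subvariations in Voisin's work on Hodge loci \cite{Voisin}. Finiteness of Galois images for motives of Hodge type $(0,0)$ was studied by Kisin and Wortmann \cite{KW}. A discrepancy similar to ours, for the cohomology of hyper-K\"ahler varieties, has recently been controlled by Tang and Zou \cite{TZ} and by Ito and Zou \cite{IZ}.

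\subsection{Structure of the Paper}

Section \ref{varsec} collects the theorems we use, carries out the reduction to number fields, and proves the criteria (a)--(c). Section \ref{discsec} proves Proposition \ref{discprop}. Theorem \ref{mainthm} produces a phantom only after an extension of the base field, and Section \ref{descentsec} removes this extension with the Hasse principle for division algebras. The two applications are completed in Section \ref{appsec}.

\section{Geometric and Abelian Variations}
\label{varsec}

\subsection{Properties of the Fibres}
\label{factssec}

All our variations contain a monodromy-stable lattice, and their local systems are semisimple \cite[\S 4.2]{HodgeII}. We use the following results.

\begin{itemize}
\item[(i)] \emph{The theorem of the fixed part} \cite[\S 4.1]{HodgeII}, \cite[Theorem 7.22]{Schmid}. The monodromy invariants of a polarizable variation form a constant subvariation. In particular, a flat section of type $(0,0)$ at one point has type $(0,0)$ everywhere. If $\mathcal{Y} \to S$ is smooth and projective and $\overline{\mathcal{Y}}$ is a smooth compactification of $\mathcal{Y}$, the invariants in $H^a(\mathcal{Y}_s, \Q)$ are the image of $H^a(\overline{\mathcal{Y}}, \Q)$.

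\item[(ii)] \emph{Hodge classes on abelian varieties.} Let $A$ be an abelian variety over a finitely generated field $K \subset \C$. After a finite extension of $K$ independent of $\ell$, the group $\Gamma_K$ acts on the $\ell$-adic cohomology of $A$ through the Mumford--Tate group, and the de Rham components of the Hodge classes on powers of $A$ are defined over $K$ \cite{DelHodge}. If $K$ is a number field, the $p$-adic comparison isomorphisms carry the $p$-adic component of each such class to its de Rham component \cite{Blasius}.

\item[(iii)] \emph{Faltings's theorems} \cite[Chapter VI]{FW}. For abelian varieties $A, B$ over a finitely generated $K \subset \C$, the representation $V_\ell A$ is semisimple, and $\Hom_{\Gamma_K}(V_\ell A, V_\ell B) = \Hom_K(A,B) \otimes \Q_\ell$. For almost all $\ell$, the image of $\Z_\ell[\Gamma_K]$ in $\End(T_\ell A)$ is the full commutant of $\End_K(A)$.

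\item[(iv)] \emph{Compatibility for geometric fibres} \cite{KM, GM}. For a smooth projective variety over a finite field, the characteristic polynomial of an algebraic self-correspondence on $H^i$ has rational coefficients. It is the same in crystalline cohomology and in $\ell$-adic cohomology for every $\ell \neq p$.

\item[(v)] \emph{Compatibility for abelian fibres.} Let $A$ be as in (ii), with $K$ a sufficiently large number field, and let $G$ be its Mumford--Tate group. For almost all places $v$ there is an element of $G(\Q)$ which is conjugate to $\Frob_v$ in $G(\Qb_\ell)$ for every $\ell \neq p$, and to the linearized crystalline Frobenius in $G(\Qb_p)$. This is \cite[Corollary 2.3.1]{Kisin}, applied to the Shimura variety of $G$ at the odd primes of hyperspecial level where $A$ has good reduction.
\end{itemize}

\noindent We also use the de Rham and crystalline comparison theorems, and their compatibility with pullbacks, K\"unneth decompositions and cycle classes \cite{Faltings, Tsuji}. Together with (iv) and (v) they give:

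\begin{lem}
\label{compatlem}
Let $V$ be a fibre of a geometric or abelian variation, defined over a sufficiently large number field $k$. For almost all places $v$, with residue characteristic $p$, the representation $V_p$ is crystalline at $v$. For such $v$ and every $\ell \neq p$, the characteristic polynomial of $\Frob_v$ on $V_\ell$ has rational coefficients and equals that of the linearized Frobenius on $D_{\mathrm{cris}}(V_p)$. \qed
\end{lem}

\noindent Here and throughout, $\Frob_v$ is a geometric Frobenius element.

\subsection{Reduction to Number Fields}
\label{reductionsec}

\begin{lem}
\label{onepointlem}
In the situation of Theorem \ref{mainthm}, if $\varphi_t \otimes \Q_\ell$ is Tate for one $t \in S(\C)$, then $\varphi_s \otimes \Q_\ell$ is Tate for every $s \in S(\C)$.
\end{lem}

\begin{proof}
Choose a finitely generated field $K$ over which the families and both points are defined. Enlarge it so that $\Gamma_K$ fixes $\varphi_t$ and the projector defining $\W_t$. The group $\pi_1^{\textrm{\'et}}(S_K, t)$ is generated by the geometric fundamental group and the copy of $\Gamma_K$ given by $t$. It therefore fixes both of these flat sections. So $\varphi \otimes \Q_\ell$ is a morphism of lisse sheaves on $S_K$, and its stalk at $s$ is equivariant.
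\end{proof}

\begin{lem}
\label{spreadlem}
It suffices to prove Theorem \ref{mainthm} when $S$, $\mathcal{X}$, $e$, $\mathcal{A}$ and $s$ are defined over $\Qb$.
\end{lem}

\begin{proof}
Let $\epsilon$ be the projector defining $\W$. By (ii), there is a finitely generated extension $L \subset \C$ of $\Qb$ over which $S, \mathcal{X}, e, \mathcal{A}, s$ are defined, and such that $\Gamma_L$ fixes $\epsilon_s$ in $\ell$-adic cohomology. Spread $S$ out to a smooth morphism $S' \to B$ of smooth quasi-projective $\Qb$-varieties with connected fibres, where $B$ has function field $L$. After shrinking $B$, the objects $\mathcal{X}$, $e$ and $\mathcal{A}$ extend to $S'$, and $S'(\C) \to B(\C)$ is a topological fibre bundle \cite[Corollaire 5.1]{Verdier}. One of its fibres is $S$.

The cycle $e$ defines a geometric variation $\V'$ on $S'$. As in Lemma \ref{onepointlem}, $\epsilon_s$ is fixed by $\pi_1^{\textrm{\'et}}(S_L, s)$, and this group surjects onto $\pi_1^{\textrm{\'et}}(S', s)$. So $\epsilon$ extends to a flat section on $S'(\C)$. This section is Hodge by (i), and defines an abelian variation $\W'$.

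The image $\Delta$ of $\pi_1(S(\C), s)$ in $\pi_1(S'(\C), s)$ is normal, so its invariants form a local subsystem $\mathbb{M} \subset \Hom(\W', \V')$. The stalk of $\mathbb{M}$ at any point is the fixed part along the fibre through that point, so $\mathbb{M}$ is a subvariation by (i). Its stalk at $s$ is $D \circ \varphi_s$, where $D$ is the commutant of the monodromy of $\V$. This has type $(0,0)$ by rigidity. Hence $\mathbb{M}$ has type $(0,0)$ everywhere. Its monodromy preserves a lattice and a definite form, and is therefore finite.

Replace $S'$ by the finite \'etale cover corresponding to the kernel of this monodromy. The cover is defined over $\Qb$, and $\varphi_s$ now extends to an isomorphism of variations $\W' \to \V'$. The fundamental group of the cover still contains $\Delta$, so $\V'$ is rigid. By Lemma \ref{onepointlem}, applied on $S'$, the assertion at $s$ follows from the assertion at any $\Qb$-point.
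\end{proof}

\noindent Combining this with (ii), we reach the situation described before Proposition \ref{discprop}. We are free to replace $k$ by a finite extension.

\subsection{Criteria for Rigidity}

\begin{lem}
\label{rigidlem}
In each of the cases (a), (b) and (c) of Theorem \ref{phantomthm}, the weight one variation $\V = R^{2n+1} f_* \Q(n)$ is rigid.
\end{lem}

\begin{proof}
The argument follows the study of abelian schemes in \cite[\S 4.4]{HodgeII}. By (i), the algebra $D$ of flat endomorphisms is a Hodge structure, with types among $(-1,1)$, $(0,0)$, $(1,-1)$. Suppose that $\V$ is not rigid, and choose $u \neq 0$ in $D_\C$ of type $(1,-1)$. Its image $\mathbb{L} \subset \V_\C$ is a nonzero local subsystem contained in $F^1$ at every point. The map in (a) kills $\mathbb{L}_s$, so (a) fails. Moreover, the Hermitian form given by the polarization is definite on $\mathbb{L}$, so $\V_\C$ has a unitary irreducible constituent.

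Let $Z$ be the centre of $D$. The circle group defining the Hodge structure acts on $Z_\C$ by algebra automorphisms. There are only finitely many of these, so the action is trivial, and $Z$ embeds in $\End(J) \otimes \Q$. In cases (b) and (c) it follows that $Z$ is a field. The isomorphism classes of irreducible constituents of $\V_\C$ are then indexed by $\Hom(Z, \C)$, and $\mathrm{Aut}(\C)$ permutes them transitively.

In case (b), complex conjugation already permutes them transitively, so all of them are unitary. The monodromy of $\V$ is then finite, and the period map is constant by (i), a contradiction. In case (c), the given unipotent element acts nontrivially on one constituent, hence on all of them, so none is unitary. This is again a contradiction.
\end{proof}

\section{The Discrepancy and $p$-adic Hodge Theory}
\label{discsec}

We now prove Proposition \ref{discprop}. Let $M \subset \Hom(\W_s, \V_s)$ be the space of monodromy invariants. Under our identification of $\W_s$ with $\V_s$ we have $M = D$, and by rigidity $M$ is a Hodge structure of type $(0,0)$.

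\subsection{Hodge--Tate Weights}

The elements of $D$ are Hodge endomorphisms of $\W_s$, so they commute with the Mumford--Tate group of $\mathcal{A}_s$, and hence with $\rho^{\W}_\ell$. The space $M_\ell$ consists of the invariants of the geometric fundamental group, which is normal in $\pi_1^{\textrm{\'et}}(S_k, s)$. It is therefore stable under $\Gamma_k$. For $d \in D_\ell = M_\ell$ the action is
\[ \sigma \cdot d = \rho^{\V}_\ell(\sigma)\, d\, \rho^{\W}_\ell(\sigma)^{-1} = c_\ell(\sigma)\, d . \]
Taking $d = 1$ shows that $c_\ell(\sigma) \in D_\ell$. The same formula shows that $c_\ell$ is a continuous homomorphism, with the same kernel as the representation $M_\ell$. It is unramified wherever $\rho^{\V}_\ell$ and $\rho^{\W}_\ell$ are.

It remains to treat a place $v \mid \ell$. Put $\mathcal{Y} = \mathcal{A} \times_S \mathcal{X}$, and choose a smooth compactification $\overline{\mathcal{Y}}$ over $k$. By Poincar\'e duality, $\W_s^\vee$ is a summand of a Tate twist of a cohomology group of $\mathcal{A}_s$, cut out by a monodromy-invariant Hodge class $\epsilon^\vee$ on $\mathcal{A}_s \times \mathcal{A}_s$. So for suitable $a$ and $b$, the space $\W_s^\vee \otimes \V_s$ is the image of a projector $\eta$ of $H^a(\mathcal{Y}_s, \Q(b))$ which equals $\epsilon^\vee \otimes e$ on one K\"unneth component and vanishes on the others. Since $\eta$ commutes with monodromy, property (i) shows that $M$ is the image of
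\[ H^a(\overline{\mathcal{Y}}, \Q(b)) \longrightarrow H^a(\mathcal{Y}_s, \Q(b)) \xrightarrow{\ \eta\ } H^a(\mathcal{Y}_s, \Q(b)) . \]

By (ii), this composite has a de Rham realization over $k$, which corresponds to its $\ell$-adic realization under the comparison isomorphism at $v$. Let $M_{\mathrm{dR}}$ be the image of the de Rham realization, with the induced filtration. The functor $D_{\mathrm{dR}}$ is exact and strictly compatible with filtrations on de Rham representations, so $D_{\mathrm{dR}}(M_\ell) = M_{\mathrm{dR}} \otimes_k k_v$ as filtered spaces. On the other hand, $M_{\mathrm{dR}} \otimes_k \C$ is $M_\C$ with its Hodge filtration, whose only jump is at $0$. So $M_\ell$ is Hodge--Tate at $v$ with all weights zero. By Sen's theorem \cite{Sen}, inertia acts on such a representation through a finite group. This proves Proposition \ref{discprop}(i).

\subsection{Newton Polygons}

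Let $v \nmid \ell$ be a place at which Lemma \ref{compatlem} holds for both $\V_s$ and $\W_s$, and let $p$ be its residue characteristic. We apply Proposition \ref{discprop}(i) to the prime $p$. It shows that $\rho^{\V}_p$ and $\rho^{\W}_p$ agree on an open subgroup of the inertia group at $v$. This subgroup is the absolute Galois group of a finite extension $F$ of the completed maximal unramified extension of $k_v$.

For a crystalline representation $U$ of $\Gal(\overline{k}_v/k_v)$ there is a Frobenius-equivariant isomorphism
\[ D_{\mathrm{cris}, F}(U) \cong D_{\mathrm{cris}, k_v}(U) \otimes W(\overline{\mathbb{F}}_p)[1/p] . \]
The slopes of $U$ and their multiplicities therefore depend only on its restriction to $F$. So $\rho^{\V}_p$ and $\rho^{\W}_p$ have the same slopes at $v$, and the characteristic polynomials of their linearized Frobenii have the same Newton polygon. By Lemma \ref{compatlem}, these are the two polynomials in Proposition \ref{discprop}(ii). \qed

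\section{Descent to the Field of Definition}
\label{descentsec}

This section does not involve the family. Related arguments, conditional on standard conjectures, appear in \cite{PVZ} and \cite[\S 2]{AL}.

\begin{prop}
\label{descentprop}
Let $X$ be a smooth projective geometrically connected variety over a finitely generated field $K \subset \C$, and put $V = H^{2n+1}(X_\C, \Q(n))$. Suppose that there is a complex abelian variety $J$ and, for every $\ell$, a Tate isomorphism $H^1(J, \Q_\ell) \cong V_\ell$. Then there is an abelian variety $A$ over $K$, with $A_\C$ isogenous to $J$, such that $H^1(A_{\overline K}, \Z_\ell)$ and $H^{2n+1}(X_{\overline K}, \Z_\ell(n))/\mathrm{torsion}$ are isomorphic $\Gamma_K$-modules for every $\ell$.
\end{prop}

\begin{proof}
By (iii), each $V_\ell$ is semisimple over a finite extension of $K$, hence over $K$. Each $V_\ell$ also carries a nondegenerate equivariant alternating form with values in $\Q_\ell(-1)$, given by hard Lefschetz and Poincar\'e duality. We abbreviate $H^1(A_{\overline K}, \Q_\ell)$ to $H^1_\ell(A)$.

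\paragraph{Embedding in an Abelian Variety:} Fix a prime $\ell_0$. Choose a finitely generated $L \supset K$ over which $J$ is defined and the isomorphism for $\ell_0$ is equivariant. Spread $J$ out to an abelian scheme over a smooth $K$-variety with function field $L$. Its first cohomology sheaf and the pullback of $V_{\ell_0}$ are isomorphic at the generic point, hence isomorphic. The fibre at a closed point is thus an abelian variety $J'$ over a finite extension $K'/K$ with $H^1_{\ell_0}(J') \cong V_{\ell_0}|_{\Gamma_{K'}}$. It follows that $V_{\ell_0}$ embeds in the induced representation $H^1_{\ell_0}(\Res_{K'/K} J')$.

Let $A_1, \dots, A_r$ represent the simple $K$-isogeny factors of $\Res_{K'/K} J'$. Write $D_i = \End_K(A_i) \otimes \Q$, and let $Z_i$ and $d_i$ be the centre and the index of this division algebra. Fix embeddings $\Qb \subset \Qb_\ell$. By (iii), for every $\ell$ we have
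\[ H^1_\ell(A_i) \otimes \Qb_\ell \cong \bigoplus_{\tau : Z_i \to \Qb} U_{i,\tau,\ell}^{\oplus d_i} , \]
where the $U_{i,\tau,\ell}$ are irreducible and pairwise non-isomorphic.

\paragraph{Multiplicities:} Spread $X$ and the $A_i$ out over a regular scheme of finite type over $\Z$ with function field $K$. Let $x$ be a closed point of residue characteristic different from $\ell$. By (iv), the trace $t(x)$ of $\Frob_x$ on $V_\ell$ is rational and independent of $\ell$. So is the trace of $z \Frob_x$ on $H^1_\ell(A_i)$, for $z \in Z_i$. The latter is $\Q$-linear in $z$, so it equals $d_i \mathrm{Tr}_{Z_i/\Q}(z\, t_i(x))$ for a unique $t_i(x) \in Z_i$. The trace of $\Frob_x$ on $U_{i,\tau,\ell}$ is then $\tau(t_i(x))$.

Let $m_{i,\tau}$ be the multiplicity of $U_{i,\tau,\ell_0}$ in $V \otimes \Qb_{\ell_0}$. Away from $\ell_0$ we have
\[ t = \sum_{i,\tau} m_{i,\tau}\, \tau \circ t_i . \]
The functions $\tau \circ t_i$ are linearly independent, by the Chebotarev density theorem and the independence of irreducible characters. Since $t$ is fixed by $\Gal(\Qb/\Q)$, the number $m_{i,\tau} = m_i$ does not depend on $\tau$. Comparing traces and using semisimplicity, we obtain for \emph{every} $\ell$
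\begin{equation}
\label{multeq}
V \otimes \Qb_\ell \cong \bigoplus_{i,\tau} U_{i,\tau,\ell}^{\oplus m_i} .
\end{equation}

\paragraph{The Hasse Principle:} We claim that $d_i$ divides $m_i$. The index of a division algebra over a number field is the least common multiple of its local indices, so we may treat one place of $Z_i$ at a time.

Let $\lambda \mid \ell$ be a finite place, with local index $\delta$. By (\ref{multeq}), the $\lambda$-component of $\Hom_{\Gamma_K}(H^1_\ell(A_i), V_\ell)$ has dimension $d_i m_i$ over $Z_{i,\lambda}$. It is a module over $D_i \otimes_{Z_i} Z_{i,\lambda}$, whose simple module has dimension $d_i \delta$. Hence $\delta \mid m_i$.

Now suppose that $D_i$ is ramified at a real place. By Albert's classification, it is a totally definite quaternion algebra on which the Rosati involution is the standard one. That involution is adjoint to an alternating form on $\Qb_\ell^2$. Since the polarization form on $U_{i,\tau,\ell} \otimes \Qb_\ell^2$ is alternating, $U_{i,\tau,\ell}$ carries a nondegenerate equivariant \emph{symmetric} form with values in $\Qb_\ell(-1)$. The alternating form on $V \otimes \Qb_\ell$ is then nondegenerate on the isotypic component $U_{i,\tau,\ell} \otimes \Qb_\ell^{m_i}$. By Schur's lemma it induces a nondegenerate alternating form on $\Qb_\ell^{m_i}$. So $m_i$ is even, which proves the claim.

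Put $A = \prod_i A_i^{m_i/d_i}$. By (\ref{multeq}), the semisimple representations $H^1_\ell(A)$ and $V_\ell$ have the same character, so they are isomorphic for every $\ell$. By (iii), $A_\C$ is isogenous to $J$.

\paragraph{Lattices:} For almost all $\ell$, the ring $\End_K(A) \otimes \Z_\ell$ is a product of matrix algebras over discrete valuation rings. The same is then true of its commutant, which for almost all $\ell$ is the image of $\Z_\ell[\Gamma_K]$ by (iii). Lattices over such a ring are determined up to isomorphism by their rational spans. So for these $\ell$, all $\Gamma_K$-stable lattices in $V_\ell$ are isomorphic. For each of the finitely many other primes, every stable lattice is realized, up to scaling, by an $\ell$-power isogeny over $K$. Such an isogeny does not affect the cohomology at other primes. Applying these isogenies to $A$ completes the proof.
\end{proof}

\section{Applications}
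\label{appsec}

\subsection{Mazur's Question}

\begin{proof}[Proof of Theorem \ref{phantomthm}]
We may replace $K$ by a finitely generated subfield over which $X$ is defined. The variation $\V = R^{2n+1} f_* \Q(n)$ is polarizable, has types $(1,0)$ and $(0,1)$, and contains a lattice. By \cite[4.4.3]{HodgeII} there are an abelian scheme $\pi : \mathcal{A} \to S$ and an isomorphism of variations $\varphi : R^1 \pi_* \Q \to \V$. Let $s$ be a point with $\mathcal{X}_s \cong X_\C$. Then $\mathcal{A}_s$ is isogenous to $J$, and $\varphi_s \otimes \Q_\ell$ is Tate for every $\ell$ by Theorem \ref{mainthm}. Proposition \ref{descentprop} now provides $A$. The last assertion is Lemma \ref{rigidlem}.
\end{proof}

\begin{rem}
If $\End(J) = \Z$, then $J$ itself has a model over $K$. Indeed, composing $\varphi_s$ with an isogeny gives an isomorphism of Hodge structures $\psi : H^1(A_\C, \Q) \to \V_s$ which is Tate for every $\ell$. It differs from a $\Gamma_K$-equivariant isomorphism by a Tate endomorphism of $H^1_\ell(A)$, and this is a scalar by (iii). So $\psi$ is $\Gamma_K$-equivariant for every $\ell$. The preimage of the integral cohomology of $X$ then defines an abelian variety over $K$ whose dual is a model of $J$.
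\end{rem}

\subsection{Variations of K3 Type}

Let $V$ be a nondegenerate quadratic space. A cocharacter of $\mathrm{SO}(V)$ is \emph{of K3 type} if the weights $1$ and $-1$ each occur once and all other weights are zero. We need two results from \cite{Moonen}, the first of which extends a theorem of Pink \cite{Pink}.

\begin{prop}[{\cite[Theorems 2.4 and 2.6]{Moonen}}]
\label{moonenprop}
~
\begin{itemize}
\item[(i)] Let $V$ be a fibre of a geometric variation of K3 type. If $\G_\ell(V)$ is reductive, then over $\Qb_\ell$ it is generated by cocharacters of K3 type.
\item[(ii)] Over an algebraically closed field of characteristic zero, let $H \subset \mathrm{SO}(V)$ be a connected reductive group generated by cocharacters of K3 type. Then $V$ is an orthogonal sum $V^H \oplus \bigoplus_a V_a$, and $H = \prod_a H_a$ with $H_a$ acting on $V_a$. For each $a$, either $\dim V_a \geq 3$ and $H_a = \mathrm{SO}(V_a)$, or $V_a = U \oplus U^\vee$ and $H_a = \mathrm{GL}(U)$.
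\end{itemize}
\end{prop}

\noindent We call the $V_a$ the \emph{blocks} of $H$, and say that they are orthogonal or linear in the two cases.

\begin{proof}[Proof of Theorem \ref{k3thm}]
We may replace $S$ by a connected finite \'etale cover. Apply the Kuga--Satake construction in families \cite[\S 5]{DelK3} to $\V \oplus \Q$. After passing to such a cover, it gives an abelian scheme $\pi : \mathcal{A} \to S$ and an embedding of variations
\begin{equation}
\label{kseq}
\textstyle\bigwedge^\bullet \V \cong C^+(\V \oplus \Q) \hookrightarrow \End(R^1 \pi_* \Q) .
\end{equation}
The target is a summand of the second cohomology of $\mathcal{A} \times_S \mathcal{A}$, twisted by $\Q(1)$. So the image $\W$ of $\V = \bigwedge^1 \V$ is an abelian variation.

\paragraph{Rigidity:} Write a very general fibre as $N \oplus T$, where $N$ is the space of Hodge classes, and let $G_0$ be its Mumford--Tate group. The connected algebraic monodromy group $H_0$ is nontrivial, because the period map is not constant. It is a normal subgroup of $G_0^{\mathrm{der}}$ by \cite[Theorem 1]{AndreMT}. By \cite{Zarhin}, $G_0^{\mathrm{der}}$ is the restriction of scalars from $E_0$ of the special orthogonal group of $T$ over $E$ if $E$ is totally real, and of the special unitary group if $E$ is CM.

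Put $m = \dim_E T$. Since $G_0^{\mathrm{der}} \neq 1$ and $\dim_{E_0} T \neq 4$, we have $m = 3$ or $m \geq 5$ in the first case, and $m \geq 3$ in the second. In both cases $G_0^{\mathrm{der}}$ is almost simple over $\Q$, has no invariants in $T$, and has commutant $E$ in $\End(T)$. Therefore $H_0 = G_0^{\mathrm{der}}$, and its commutant $\End(N) \times E$ consists of Hodge endomorphisms. So $\V$ is rigid, and Theorem \ref{mainthm} applies to $\W \cong \V$.

\paragraph{Comparing the Groups:} Fix any $s \in S(\C)$. Put $V = \V_s \otimes \Qb_\ell$, and let $H$ and $G$ be the base changes to $\Qb_\ell$ of $\G_\ell(\V_s)$ and $\MT(\V_s)$. By Corollary \ref{maincor}, $H$ is reductive and $H \subset G$. By Theorem \ref{mainthm}, $H$ is the image of the connected $\ell$-adic monodromy group of $\mathcal{A}_s$. By Faltings's theorem, that group and the Mumford--Tate group of $\mathcal{A}_s$ have the same invariants in $\End(H^1_\ell(\mathcal{A}_s))$. Using (\ref{kseq}) we conclude that
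\begin{equation}
\label{inveq}
\textstyle (\bigwedge^\bullet V)^H = (\bigwedge^\bullet V)^G .
\end{equation}
In particular $V^H = V^G$.

Both groups are generated by cocharacters of K3 type. For $H$ this is Proposition \ref{moonenprop}(i), and $G$ is generated by the conjugates of the Hodge cocharacter. So Proposition \ref{moonenprop}(ii) applies to both. It shows that the nontrivial irreducible $H$-summands of $V$ are pairwise non-isomorphic. Hence each block of $G$ is a sum of blocks of $H$.

The invariants in the exterior algebra of an orthogonal block have dimension $2$. For a linear block $U \oplus U^\vee$ they have dimension $\dim U + 1$. For either group, the dimension of the invariants in $\bigwedge^\bullet V$ is $2^{\dim V^G}$ times the product of these numbers over its blocks. Since $H \subset G$, equation (\ref{inveq}) forces $H$ and $G$ to have the same invariants in $\bigwedge^\bullet V_a$ for each block $V_a$ of $G$.

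If $V_a$ is orthogonal, these invariants have dimension $2$. So $V_a$ is a single block of $H$, and it is orthogonal because $\dim V_a \geq 3$. If $V_a = U \oplus U^\vee$ is linear, decompose $U = \bigoplus_j U_j$ into irreducible $H$-modules. No $U_j$ is self-dual, as it would otherwise occur twice in $V$. The blocks of $H$ in $V_a$ are therefore the $U_j \oplus U_j^\vee$, and
\[ \prod_j (\dim U_j + 1) = \dim U + 1 . \]
This forces $U$ to be irreducible. So $H$ and $G$ have the same blocks, of the same kinds, and $H = G$.
\end{proof}

\end{document}
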